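\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aut}{\mathrm{Aut}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{Limit groups, right-angled groups\\ and products of trivalent trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

As subgroups of locally compact groups, limit groups imitate free groups well as long as discreteness is not required. Barlev and Gelander \cite{BG}, following \cite{BGSS}, showed that a locally compact group with a nondiscrete nonabelian free subgroup contains a nondiscrete copy of every nonabelian limit group. This applies to $\Aut(T)$, where $T$ denotes, here and below, the trivalent tree. Their embeddings come from the Baire category theorem, which gives no control on how far an element moves a point. Discrete embeddings are another matter. A torsion free discrete subgroup of $\Aut(T)$ is free, so one has to allow a product of several trees.

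Few groups are known to act properly on a finite product of locally finite trees. The standard examples are products of free groups, lattices such as those of Burger and Mozes \cite{BM}, certain wreath products, and finitely generated subgroups of $\mathrm{SL}_2$ over global function fields. Fisher, Larsen, Spatzier and Stover \cite{FLSS} raised the problem for surface groups, and Button \cite{Bu1,Bu2} studied it in general. Limit groups, like many other groups of geometric origin, virtually embed in right-angled Artin groups. The central question is therefore:

\begin{ques}[Button \cite{Bu1}]\label{ques}
Does every right-angled Artin group act properly on a finite product of locally finite trees?
\end{ques}

Button presented evidence for a negative answer. We show that the answer is positive, that trivalent trees suffice, and that the orbit map can be made almost a homothety. Products of trees carry the $\ell^1$ metric, and $|\gamma|$ is the word length in the standard generators.

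\begin{thm}\label{thm:main}
Let $\Gamma$ be the right-angled Artin group or the right-angled Coxeter group of a finite graph with chromatic number $\chi$. For every $\epsilon\in(0,1)$ there are a homomorphism $\Gamma\to\Aut(T)^\chi$, a point $o\in T^\chi$ and a constant $\kappa>0$ such that
$$
 (1-\epsilon)\kappa|\gamma|\le d(o,\gamma o)\le\kappa|\gamma|\qquad\text{for all }\gamma\in\Gamma .
$$
In particular, $\Gamma$ is isomorphic to a discrete subgroup of $\Aut(T)^\chi$.
\end{thm}

By contrast, Bader, Bensaid and Petyt \cite[Corollary 5.3]{BBP} proved that a right-angled Artin group embeds \emph{isometrically} in a finite product of locally finite trees only if it is a direct product of free groups, even when no equivariance is required.

Call a finitely generated group \emph{virtually special} if some finite index subgroup embeds in a finitely generated right-angled Artin or Coxeter group. For groups which are virtually compact special in the sense of Haglund and Wise \cite{HW1}, this embedding can be taken to be undistorted.

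\begin{cor}\label{cor:special}
Every virtually special group acts properly on a finite product of trivalent trees. If the group is virtually compact special, the action can be chosen so that orbit maps are quasi-isometric embeddings.
\end{cor}

Here the group may permute the factors. This cannot be avoided, by an example in \cite[Section 6]{Bu1}.

\begin{cor}\label{cor:list}
The following groups act on finite products of trivalent trees with quasi-isometrically embedded orbits:
\begin{enumerate}
\item all limit groups;
\item all hyperbolic groups acting properly and cocompactly on CAT(0) cube complexes, in particular the fundamental groups of closed hyperbolic $3$-manifolds.
\end{enumerate}
Moreover, every finitely generated Coxeter group acts properly on such a product.
\end{cor}

In view of \cite{JS}, the groups $\Aut(T)^n$ also contain discrete hyperbolic subgroups of arbitrarily large cohomological dimension.

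\medskip

Without local finiteness, the analog of Theorem \ref{thm:main} is due to Dranishnikov and Januszkiewicz \cite{DJ}; see \cite{BBF} for actions of other groups on products of quasi-trees. Let $W$ be a right-angled Coxeter group with standard generating set $S$. Call $S_0\subset S$ \emph{independent} if no two of its elements commute, and let $|\gamma|_{S_0}$ be the number of letters from $S_0$ in a shortest word for $\gamma$. The walls of type $S_0$ are dual to a tree, usually of infinite valence, in which $\gamma$ moves the base vertex a distance $|\gamma|_{S_0}$. We deduce Theorem \ref{thm:main} from the fact that this action can be approximated uniformly by actions on $T$.

\begin{thm}\label{thm:one}
For every $\epsilon>0$ there is $\kappa>0$, depending only on $\epsilon$ and $|S|$, with the following property. For every independent set $S_0\subset S$ there are an action of $W$ on $T$ and a point $o\in T$ such that
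$$
 \kappa\big(|\gamma|_{S_0}-\epsilon|\gamma|\big)\le d(o,\gamma o)\le\kappa|\gamma|_{S_0}\qquad\text{for all }\gamma\in W .
$$
\end{thm}

An error term is necessary. If $a$ fixes $o$ and $t$ is arbitrary, local finiteness forces some $t^{-1}a^mt$ with $m>0$ to fix $o$. So cancellation cannot be prevented, as it is in a ping-pong argument, and we must bound its total amount instead.

Our action is random. Edges of a tree are encoded by strings of binary vectors. Each generator modifies its own coordinate by a random function of the coordinates of the generators with which it does not commute, as in a Feistel cipher. The defining relations then hold identically, whatever the dimension of $W$. The generators in $S_0$ are further twisted by a centralizing element, in the spirit of \cite{BGSS,BG}. We show that a deep cancellation remains exponentially unlikely after all the randomness at smaller depths has been fixed, and a generating function argument then controls all words at once. Following a word down the levels of a randomly labelled rooted tree is a method familiar from Ab\'ert and Vir\'ag \cite{AV}; see also \cite{AG}. The construction needs the full supply of random choices in the automorphism group of a tree, and it says nothing about products of algebraic groups over local fields.

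\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Right-angled groups}\label{sec:RA}

Let $\Lambda$ be a finite nonempty simple graph with vertex set $S$. The right-angled Artin group $A_\Lambda$ is generated by $S$, subject to the relations that adjacent vertices commute. The right-angled Coxeter group $W_\Lambda$ has the additional relations $s^2=1$.

For a vertex $v$ of a graph, let $D(v)$ be the set of vertices which are distinct from $v$ and not adjacent to it. Note that $a\in D(v)$ if and only if $v\in D(a)$.

\begin{defn}
A word in the vertices is \emph{reduced} if between any two occurrences of a letter $v$ there is a letter from $D(v)$.
\end{defn}

By a theorem of Tits (see \cite[Section 3.4]{Da}), the reduced words are exactly the shortest words for the elements of $W_\Lambda$, and two reduced words for the same element differ by interchanges of commuting letters. In particular $|\gamma|_{S_0}$ is well defined.

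\begin{defn}
The \emph{double} $\hat\Lambda$ has vertex set $S\sqcup S'$, where $S'=\{s':s\in S\}$. Two of its vertices are adjacent if the underlying vertices of $\Lambda$ are. Thus $s$ and $s'$ are not adjacent.
\end{defn}

The rule $s\mapsto ss'$ defines a homomorphism $A_\Lambda\to W_{\hat\Lambda}$ (cf.\ \cite{HsW}). It takes shortest words to reduced words, since a failure of reducedness would come from letters $s$ and $s^{-1}$ separated only by letters adjacent to $s$. So it is an embedding which doubles word lengths.

Let us deduce the other results from Theorem \ref{thm:one}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\Lambda$ and $\hat\Lambda$ have the same chromatic number, it is enough to treat Coxeter groups. Partition $S$ into $\chi$ independent sets, apply Theorem \ref{thm:one} to each of them with $\epsilon/\chi$ in place of $\epsilon$, and add the inequalities. The stabilizer of $o$ is open in $\Aut(T)^\chi$ and no nontrivial element of $\Gamma$ maps into it, so the homomorphism is injective with discrete image.
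\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:special} and \ref{cor:list}]
Suppose that a subgroup $\Gamma_0$ of index $m$ in $\Gamma$ embeds in a right-angled group. By Theorem \ref{thm:main} it acts properly on some $T^\chi$, and its orbit maps are quasi-isometric embeddings if it is undistorted. Consider the induced action of $\Gamma$ on $(T^\chi)^m$. The projection to one of the $m$ factors is Lipschitz and equivariant for the given action of $\Gamma_0$, so the induced action inherits both properties.

Limit groups are virtually compact special by Wise \cite[Chapter 18]{Wi}, and so are cocompactly cubulated hyperbolic groups by Agol \cite{Ag}. Closed hyperbolic $3$-manifold groups are cocompactly cubulated \cite{BW}. Finitely generated Coxeter groups are virtually special by \cite{HW2}.
\end{proof}

The rest of the paper proves Theorem \ref{thm:one}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

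\section{Separating the letters of a reduced word}\label{sec:sep}

Fix a finite graph with vertex set $V$ and a reduced word $v_1\cdots v_k$. We call $1,\ldots,k$ the \emph{positions} and $v_i$ the \emph{type} of $i$. Intervals such as $(i,j)$ and $[1,j)$ are sets of positions. Later, each position will consult a random bit, and positions consulting the same bit may cancel each other. The lemma below will show that this cannot go on for long.

\begin{defn}\label{def:pattern}
A \emph{pattern} is a partition of the positions into classes, each consisting of positions of one type, in which some classes are declared \emph{fresh}. A position is fresh if its class is. A pattern $\cP'$ \emph{refines} $\cP$ if every class of $\cP$ is a union of classes of $\cP'$, and every position which is fresh in $\cP$ is fresh in $\cP'$.

Say that $j$ \emph{sees} an interval $I$ if some fresh class with type in $D(v_j)$ meets $I$ in an odd number of positions. A refinement $\cP'$ of $\cP$ is \emph{good} if:
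\begin{itemize}
\item[(a)] whenever $j$ sees $[1,j)$ in $\cP$, the position $j$ is fresh in $\cP'$;
\item[(b)] whenever $i<j$ and $j$ sees $(i,j)$ in $\cP$, the positions $i,j$ lie in different classes of $\cP'$.
\end{itemize}
\end{defn}

A refinement of a good refinement of $\cP$ is again a good refinement of $\cP$. Let $\ell(n)$ be the number of binary digits of $n$, with $\ell(0)=0$, and set
$$
 H=|V|\,\ell(k),\qquad Q=H(H+1).
$$

\begin{lem}\label{lem:sep}
Let $\cP_0,\ldots,\cP_Q$ be patterns, each a good refinement of the previous one. If $\cP_0$ has a fresh position, then $\cP_Q$ has a fresh class with exactly one element.
\end{lem}

\begin{proof}
Let $x$ be the first fresh position of $\cP_0$. Let $U$ be the smallest set of positions which contains $x$ and which, together with $i$, contains every $j>i$ with $v_j\in D(v_i)$. Since the word is reduced, $U$ also contains, together with $i$, every later position of type $v_i$. For an interval $I$, let $n_a(I)$ be the number of positions of type $a$ in $U\cap I$, and put
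$$
 \sigma(I)=\sum_{a\in V}\ell(n_a(I))\le H .
$$

\noindent\textbf{Step I.} \emph{If all positions of $U\cap[1,p]$ are fresh in $\cP_t$, then they lie in distinct classes of $\cP_{t+H}$.}

Call two positions $i<j$ of $U\cap[1,p]$ a \emph{tight pair} for a pattern if they lie in the same class, while the positions of $U\cap(i,j)$ lie in distinct classes. Any interval which contains two positions of $U\cap[1,p]$ from one class contains a tight pair: take two such positions at minimal distance.

Let $i<j$ be a tight pair for $\cP_{t'}$, where $t'\ge t$. As the word is reduced, some type $a\in D(v_j)$ occurs in $(i,j)$. All positions of type $a$ in $(i,j)$ belong to $U$, and in particular $\sigma((i,j))\ge1$. Suppose that $t'>t$. These positions are fresh in $\cP_{t'-1}$, so by (b) every class of $\cP_{t'-1}$ of type $a$ meets $(i,j)$ in an even number of positions. Hence $(i,j)$ contains a tight pair $i'<j'$ for $\cP_{t'-1}$. The interval $(i',j')$ contains at most one position from each of these classes, so
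$$
 n_a((i',j'))\le\tfrac12\,n_a((i,j)),\qquad\text{whence}\qquad\sigma((i',j'))<\sigma((i,j)).
$$
A tight pair for $\cP_{t+H}$ would thus produce $H+1$ distinct values of $\sigma$ between $1$ and $H$, which is impossible.

\medskip

Call $p\ge x$ \emph{settled} in a pattern if every position of $U\cap[1,p]$ is fresh and is the first element of its class. This property passes to refinements, and $x$ is settled in $\cP_0$.

\medskip

\noindent\textbf{Step II.} \emph{If $p<k$ is settled in $\cP_t$, then some $p'>p$ is settled in $\cP_{t+1+H}$, where $p'=k$ or $\sigma([1,p'])>\sigma([1,p])$.}

Let $p'>p$ be minimal such that
$$
 n_a((p,p'])\ge\max\{1,n_a([1,p])\}\quad\text{for some }a\in V,
$$
and put $p'=k$ if there is no such position. The last assertion of Step II is then clear.

Let $j\in U\cap(p,p']$. Since $j\neq x$, some earlier position of $U$ has a type $a\in D(v_j)$. By minimality of $p'$ we have $n_a((p,j))<\max\{1,n_a([1,p])\}$. It follows that $n_a([1,p])>0$ and $n_a((p,j))<n_a([1,p])$. The positions of type $a$ in $U\cap[1,p]$ are the first elements of distinct fresh classes of $\cP_t$, and these classes are contained in $U$. Therefore one of these positions, say $i$, is the only element of its class in $[1,j)$.

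By (a), $j$ is fresh in $\cP_{t+1}$. By (b), its class in $\cP_{t+1}$ contains no position smaller than $i$. Every position of type $v_j$ larger than $i$ belongs to $U$, so this class is contained in $U$. As this holds for all $j\in U\cap(p,p']$, Step I applied to $p'$ and $\cP_{t+1}$ shows that $p'$ is settled in $\cP_{t+1+H}$.

\medskip

Since $\sigma([1,x])=1$, at most $H$ applications of Step II show that $k$ is settled in $\cP_Q$. The class of $x$ is contained in $U$, so it is $\{x\}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A strategy for controlling all words at once}\label{sec:nest}

A union bound over words cannot prove Theorem \ref{thm:one}. If a short word happens to cancel, then a word containing many copies of it cancels many times, at no further cost in probability. The next lemma, whose proof resembles the Golod--Shafarevich count, deals with such repetitions.

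Let $V$ be a finite alphabet, let $\cG_{-1}\subset\cG_0\subset\cG_1\subset\cdots$ be $\sigma$-algebras in a probability space, and let $\delta_0,\delta_1,\ldots$ be positive numbers. Suppose that for every nonempty word $u$ over $V$ and every $j\ge0$ we are given an event
\begin{equation}\label{eq:A}
 A_j(u)\in\cG_j\qquad\text{with}\qquad\BP(A_j(u)\mid\cG_{j-1})\le\delta_j^2 .
\end{equation}

\begin{defn}
At a given point of the probability space, a \emph{nest} in a word $u$ is a finite set $\cN$ of pairs $(I,j)$, where $I$ is a nonempty interval of positions of $u$ and $j\ge0$, such that:
\begin{itemize}
\item for $(I,j)\in\cN$ the event $A_j(u_I)$ holds, where $u_I$ is the subword on $I$;
\item if $(I,j),(I',j')\in\cN$ are distinct and $j\le j'$, then either $I\cap I'=\emptyset$, or $I\subseteq I'$ and $j<j'$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:nest}
With probability at least $1-8\sum_j\delta_j$, every nest $\cN$ in every word $u$ satisfies
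$$
 \prod_{(I,j)\in\cN}\delta_j^{-1}\le2\,(4|V|)^{|u|}.
$$
\end{lem}

\begin{proof}
Give the pair $(u,\cN)$ the weight $(4|V|)^{-|u|}\prod_{(I,j)\in\cN}\delta_j^{-1}$. For $j\ge-1$ let $z_j(u)$ be the total weight of the nests in $u$ all of whose indices are at most $j$. It is $\cG_j$-measurable. Set
$$
 Z_j=\sum_uz_j(u),\qquad B_j=\delta_j^{-1}\sum_{u\ne\emptyset}\mathbf 1_{A_j(u)}\,z_{j-1}(u),
$$
where the first sum includes the empty word. Thus $B_j$ is the total weight of the pairs $(u,\cN)$ in which the largest index is $j$ and is carried by the whole word.

A word with a nest decomposes uniquely as a concatenation of uncovered letters and maximal intervals of the nest, and weights multiply. Hence
$$
 Z_j=\sum_{n\ge0}\big(\tfrac14+B_0+\cdots+B_j\big)^n .
$$
So $Z_j\le2$ on the event $E_j=\{B_0+\cdots+B_j\le\frac14\}\in\cG_j$, where $E_{-1}$ is the whole space. By \eqref{eq:A},
$$
 \BE(B_j\mathbf 1_{E_{j-1}})\le\delta_j\,\BE(Z_{j-1}\mathbf 1_{E_{j-1}})\le2\delta_j .
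$$
If some $E_j$ fails, then by considering the first failure we get $\sum_jB_j\mathbf 1_{E_{j-1}}>\frac14$. By Markov's inequality this has probability at most $8\sum_j\delta_j$. Otherwise $Z_j\le2$ for all $j$, so every single weight is at most $2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A random action on a tree}\label{sec:action}

From now on $W=W_\Lambda$, the set $S_0\subset S$ is independent, and $V=S\sqcup S'$ is the vertex set of $\hat\Lambda$. The sets $D(v)$ refer to $\hat\Lambda$. We first act on a tree $\cT$ of larger valence, and then pass to $T$.

\subsection{The moves}

Let $Y=\BF_2^V$, with standard basis $(\mathbf e_v)_{v\in V}$. A \emph{digit} is either an element of $Y$, or a symbol $y^\dagger$ with $y\in Y\setminus\{0\}$. Digits of the second kind are \emph{frozen}, and the coordinates of $y^\dagger$ are by definition those of $y$.

The vertices of $\cT$ are the expressions $+w$ and $-w$, where $w$ is a finite string of digits. Each vertex is joined to those obtained from it by appending a digit on the right, and $+\emptyset$ is joined to $-\emptyset$ by an edge $e$. We name every other edge after its endpoint farther from $e$. The \emph{height} of the edge $\pm w$ is the length $|w|$, and $e$ has height $0$.

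Let $\iota\in\Aut(\cT)$ change the sign. Define $\theta\in\Aut(\cT)$ on vertices by
$$
 +w\mapsto+0w,\quad-0w\mapsto-w,\quad-\emptyset\mapsto+\emptyset,\quad
 -yw\mapsto+y^\dagger w,\quad-y^\dagger w\mapsto+yw,
$$
where $y\in Y\setminus\{0\}$. This is a translation along the line formed by the strings of zeros, and $\iota\theta\iota=\theta^{-1}$. On an edge it acts in one of three ways:
\begin{itemize}
\item a \emph{push}, $e\mapsto+0$ or $+w\mapsto+0w$, raises the height by one;
\item a \emph{pop}, $-0\mapsto e$ or $-0w\mapsto-w$, lowers the height by one;
\item a \emph{turn} keeps the height, changes the sign from $-$ to $+$, and freezes or unfreezes the first digit.
\end{itemize}

A \emph{variable of type $v$} is a pair $(v,X)$, where $X$ is a finite string over $\BF_2^{D(v)}$ which, if $v\in S$, does not begin with $0$. Its \emph{length} is that of $X$. A string of digits $w$ determines a variable $X_v(w)$ of type $v$: project each digit to its coordinates in $D(v)$ and then, if $v\in S$, delete the initial zeros. For $v\in S'$ nothing is deleted.

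Let $f$ be a random function from the set of variables to $\BF_2$. We set $f(s,\emptyset)=0$ for $s\in S$, and take all other values independent and uniform. Define $F_v(\pm y_1\cdots y_n)=\pm\tilde y_1\cdots\tilde y_n$, where
$$
 \tilde y_i=\begin{cases}
 y_i&\text{if $y_i$ is frozen},\\
 y_i+f\big(X_v(y_1\cdots y_{i-1})\big)\,\mathbf e_v&\text{otherwise.}
 \end{cases}
$$
This is an automorphism of $\cT$ fixing $e$, and we let it act on unsigned strings too. Its \emph{section} $F_v|_\pi$ at a string $\pi$ is given by $F_v(\pi w)=F_v(\pi)\,F_v|_\pi(w)$.

Let $\cF_n$ be the $\sigma$-algebra generated by the values of $f$ on variables of length less than $n$. The action of $F_v$ on edges of height at most $n$ is $\cF_n$-measurable. We call $\iota$, $\theta$ and the $F_v$ the \emph{moves}.

\begin{lem}\label{lem:rep}
For every $N\ge1$ there is a homomorphism $\rho:W\to\Aut(\cT)$ with
$$
 \rho(s)=F_s\quad(s\notin S_0),\qquad\rho(s)=F_{s'}\,F_s\,\iota\,\theta^N\,F_{s'}\quad(s\in S_0).
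$$
\end{lem}

\begin{proof}
The map $F_v$ changes only $v$-coordinates, and the change depends only on the coordinates in $D(v)$ and on which digits are frozen. Hence $F_v^2=1$, and $F_v$ commutes with $F_a$ whenever $v,a$ are adjacent. Every $F_v$ commutes with $\iota$.

Let $s\in S$. Then $F_s$ never changes the first digit, and $X_s(w)$ is unaffected by inserting an initial $0$ in $w$ or by freezing or unfreezing a digit. So $F_s$ commutes with $\theta$. Since $\iota\theta^N$ is an involution, it follows that $\rho(s)^2=1$ in both cases. Finally, if $s,t\in S$ are adjacent then one of them, say $t$, is not in $S_0$, and $F_t$ commutes with each factor of $\rho(s)$.
\end{proof}

\subsection{Passing to the trivalent tree}

\begin{lem}\label{lem:trivalent}
The group generated by the moves acts on $T$, and there is a point $o\in T$ with the following property. If an element $\phi$ takes $e$ to an edge of height $h$ with $h'$ unfrozen digits, then
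$$
 2|V|\,h'\le d(o,\phi o)\le2|V|\,h .
$$
\end{lem}

\begin{proof}
Divide the edges at a vertex $\pm w$ into two halves, each labelled by $Y$. In the forward half, $\pm wy$ has label $y$. In the backward half, $\pm wy^\dagger$ has label $y$, and the edge leading towards $e$ (or $e$ itself, if $w=\emptyset$) has label $0$.

Every move takes halves to halves and acts on their labels by translations. For $F_v$ and $\iota$ this is immediate. The map $\theta$ preserves all labels, and it interchanges the words forward and backward only at the vertex $-\emptyset$.

Let $q=|V|\ge2$ and fix a complete flag of subspaces $Y=Y_0>Y_1>\cdots>Y_q=0$. The cosets of $Y_0,\ldots,Y_{q-1}$ form a finite rooted binary tree, on which translations act. Replace each vertex of $\cT$ by two copies of this tree, one for each half, with their roots joined by an edge. Attach the edge labelled $y$ to the coset $y+Y_{q-1}$ in the appropriate copy. The result is a trivalent tree, and the action extends to it canonically.

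The midpoints of two adjacent edges of $\cT$ are now at distance $2q$ if the edges lie in different halves at their common vertex, and are closer otherwise. The geodesic from $e$ to $\phi e$ passes through $h$ vertices of $\cT$ and changes halves at exactly $h'$ of them. Take $o$ to be the midpoint of $e$.
\end{proof}

\subsection{Excursions}

Sequences of moves will be listed in the order in which they are applied. The \emph{expansion} of a reduced word $s_1\cdots s_g$ over $S$ is obtained by replacing each $s\notin S_0$ by $F_s$, and each $s\in S_0$ by
$$
 F_{s'},\ \underbrace{\theta,\ldots,\theta}_N,\ \iota,\ F_s,\ F_{s'} .
$$
Its total effect is $\rho(s_g\cdots s_1)$. A \emph{program} is a sequence of consecutive moves in an expansion. Its \emph{type word} is the word over $V$ formed by the indices of its moves $F_v$.

The type word is reduced, because the substitution $s\mapsto s'ss'$ for $s\in S_0$ preserves reducedness. The moves $\theta,\ldots,\theta,\iota$ occur exactly in front of the moves $F_s$ with $s\in S_0$. So a type word of length $k\ge1$ belongs to at most $(N+2)^2$ programs, each with at most $(k+1)(N+2)$ moves.

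The \emph{trajectory} of a program is the sequence of successive images of $e$. Along a run of $\theta$'s it makes some pops, then at most one turn, and then only pushes.

\begin{defn}
An \emph{excursion} of a trajectory is an interval of moves which begins with a push, from height $h$ say, and ends with the first return to height $h$. Inside it, \emph{relative height} means height minus $h$. The \emph{height} of the excursion is its largest relative height. The excursion \emph{turns} if it makes a turn at relative height $1$. We say that a program \emph{is an excursion} if the whole program is an excursion of its own trajectory.
\end{defn}

Two excursions of a trajectory are nested or disjoint, and distinct excursions of the same height are disjoint. Each pop is the last move of exactly one excursion. Around a highest point of an excursion $\mu$ of height $R$ there is a chain of excursions
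\begin{equation}\label{eq:spine}
 \mu_1\subset\mu_2\subset\cdots\subset\mu_R=\mu,
\end{equation}
where $\mu_n$ has height $n$ and starts at relative height $R-n$ in $\mu$.

\begin{lem}\label{lem:local}
Let $\mu$ be an excursion of a trajectory, starting from the edge $+\zeta$ (or from $e$, in which case $\zeta=\emptyset$).
\begin{enumerate}
\item The program $\mu$ is an excursion. Between its first and last moves, the given trajectory consists of edges $\pm\pi w$ with $|w|=|\zeta|$, where $\pm\pi$ runs through the trajectory of $\mu$ itself. The string $w$ starts as $\zeta$ and is changed only by the moves $F_v$, which replace it by $F_v|_\pi(w)$.
\item Some move $F_v$ with $v\in S'$ is applied at a highest point of $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that if $\pi\neq\emptyset$ then the effect of any move on the initial part $\pm\pi$ of an edge $\pm\pi w$ does not depend on $w$, and that $\theta$ and $\iota$ leave $w$ unchanged. For (2), consider a push which reaches the largest height, and the first pop after it. They lie in different runs of $\theta$'s, and between two runs there is a move $F_{s'}$.
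\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{High excursions are unlikely}\label{sec:prob}

In this section $R$ is a power of $2$, sufficiently large in terms of $|V|$ alone, and $r=R/16$.

\begin{defn}
Let $R/2\le b\le R$. A \emph{test} of size $R$ and depth $b$ consists of:
\begin{itemize}
\item a reduced word $v_1\cdots v_k$ over $V$ with $k\le R^2$;
\item strings of digits $\pi_1,\ldots,\pi_k$ of length at most $b$, such that $|\pi_i|=b$ for some $i$ with $v_i\in S'$;
\item strings of digits $\zeta,\zeta'$ of length $r$, such that at most $r/2$ digits of $\zeta$ are frozen.
\end{itemize}
The test \emph{succeeds} if $F_{v_k}|_{\pi_k}\circ\cdots\circ F_{v_1}|_{\pi_1}(\zeta)=\zeta'$.
\end{defn}

We need to bound the probability of success given $\cF_b$. We begin by conditioning on far fewer values.

\subsection{Conditioning on few variables}

\begin{lem}\label{lem:few}
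Fix a test of size $R$ and depth $b$, and a set $\cK$ of at most $R^6$ variables of length less than $b$. Given any values of $f$ on $\cK$, the test succeeds with probability at most $2^{-R/100}$.
\end{lem}

\begin{proof}
Put $\zeta_0=\zeta$ and $\zeta_i=F_{v_i}|_{\pi_i}(\zeta_{i-1})$, and write $\zeta_i[n]$ for the $n$-th digit of $\zeta_i$. We call $n$ a \emph{level}, and say that it is \emph{active} if $\zeta[n]$ is not frozen. For $1\le n\le r+1$ set
$$
 X_i^n=X_{v_i}\big(\pi_i\,\zeta_{i-1}[1]\cdots\zeta_{i-1}[n-1]\big).
$$
At an active level
\begin{equation}\label{eq:digit}
 \zeta_i[n]=\zeta_{i-1}[n]+f(X_i^n)\,\mathbf e_{v_i},
\end{equation}
and at the other levels $\zeta_i[n]=\zeta[n]$.

The \emph{parent} of a variable is obtained by deleting its last entry, and a variable of length $0$ is its own parent. The parent of $X_i^{n+1}$ is always $X_i^n$. It suffices to prove the bound after conditioning on a larger set. So add to $\cK$ the variables of length $0$ and the parents of the $X_i^1$, and close it under taking parents. Now $|\cK|\le R^8$, and all its elements still have length less than $b$.

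\medskip

\noindent\textbf{The patterns.} We reveal the values $f(X_i^n)$ level by level. Let $\cH_n$ be the information available before level $n$, namely the values of $f$ on
$$
 \cK_n=\cK\cup\{X_i^{n'}:i\le k,\ n'<n\}.
$$
It determines all the $X_i^n$. Define a pattern $\cP_n$ by putting $i,j$ in the same class if $X_i^n=X_j^n$, and calling $i$ fresh if $X_i^n\notin\cK_n$. Given $\cH_n$, the values of $f$ on the fresh classes are independent and uniform.

Equal variables have equal parents, and the parent of an element of $\cK_{n+1}$ lies in $\cK_n$. Hence $\cP_{n+1}$ refines $\cP_n$. Moreover $\cP_1$ has a fresh position, since one of the $X_i^1$ has length $b$.

Suppose that a fresh class of $\cP_l$ of type $a$ meets an interval $I$ in an odd number of positions. Then for every $n\ge l$ so does one of the fresh classes of $\cP_n$ into which it splits. Therefore
\begin{equation}\label{eq:uniform}
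 \sum_{i\in I,\ v_i=a}f(X_i^n)\quad\text{is uniform given }\cH_n,\text{ for all }n\ge l .
\end{equation}

\noindent\textbf{The blocks.} Let $m=\lfloor\sqrt{r/2}\rfloor$. Choose $m$ disjoint intervals of levels, called blocks, each containing $m$ active levels. Call a block $[l,l')$ \emph{good} if the refinement $\cP_{l'}$ of $\cP_l$ satisfies (a) and (b) of Definition \ref{def:pattern}, and in addition:
\begin{itemize}
\item[(c)] if $\cP_l$ has a fresh class with one element, then $\zeta_k[n]\neq\zeta'[n]$ for some $n\in[l,l')$.
\end{itemize}
This event is determined by $\cH_{l'}$. We bound the probability that it fails, given $\cH_l$.

For (a), suppose that $j$ sees $[1,j)$ in $\cP_l$ through a class of type $a\in D(v_j)$. By \eqref{eq:digit} and \eqref{eq:uniform}, at every active level $n\ge l$ the $a$-coordinate of $\zeta_{j-1}[n]$ is uniform given $\cH_n$. If $j$ is not fresh in $\cP_{l'}$, then $X_j^{l'}$ equals an element of $\cK$ or some $X_i^{n'}$ with $n'<l'$. Fix one of these at most $R^8+kr$ possibilities. Pad both strings with zeros on the left and align their right ends. The entry of $X_j^{l'}$ coming from level $n$ then has to equal either an entry fixed in advance, or an entry coming from the earlier level $n-(l'-n')$. In both cases the required value is determined by $\cH_n$. So this possibility has probability at most $2^{-m}$.

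For (b), suppose that $j$ sees $(i,j)$ in $\cP_l$ through a class of type $a$. If $X_i^{l'}=X_j^{l'}$, then $v_i=v_j$, and $\zeta_{i-1}[n]$ and $\zeta_{j-1}[n]$ have the same $a$-coordinate throughout the block. So the sum \eqref{eq:uniform} for $I=(i,j)$ vanishes at all $m$ active levels, which has probability $2^{-m}$.

For (c), apply \eqref{eq:uniform} to $I=[1,k]$. At each active level of the block, a coordinate of $\zeta_k[n]$ is uniform given $\cH_n$. So (c) fails with probability at most $2^{-m}$.

Altogether, given $\cH_l$, the block is not good with probability at most
$$
 \big(k(R^8+kr)+k^2+1\big)2^{-m}\le2^{-m/2}.
$$

\noindent\textbf{Conclusion.} Let $Q=O(\log^2R)$ be as in Lemma \ref{lem:sep}. Suppose that $Q+1$ blocks are good, and consider the patterns at the beginnings of these blocks. Each is a good refinement of the previous one, so the last has a fresh class with one element. By (c) the test fails. Success therefore requires at least $m-Q$ blocks which are not good, and has probability at most
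$$
 2^m\,2^{-m(m-Q)/2}=2^{-(1+o(1))R/64}\le2^{-R/100}.\qedhere
$$
\end{proof}

\subsection{Conditioning on all short variables}

The same bound cannot hold for all values of $f$ on the variables of length less than $b$, but a similar one holds for most values. The reduction to few variables is done by a moment computation, and is akin to presampling for random oracles \cite{Un}.

Let $\Omega_{R,b}\in\cF_b$ be the event that every test of size $R$ and depth $b$ satisfies
$$
 \BP(\text{success}\mid\cF_b)\le2^{-R/200},
$$
and let $\Omega_R=\bigcap_{R/2\le b\le R}\Omega_{R,b}\in\cF_R$.

\begin{prop}\label{prop:all}
$\BP(\Omega_R)\ge1-2^{-R}$.
\end{prop}

\begin{proof}
Fix a test of depth $b$, let $p=\BP(\text{success}\mid\cF_b)$, and put $M=R^3$. Let $f_1,\ldots,f_M$ be copies of $f$ which coincide on the variables of length less than $b$ and are otherwise independent. Then $\BE(p^M)$ is the probability that the test succeeds for all of them.

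Run the test for $f_1,f_2,\ldots$ in turn. Each run reads at most $kr\le R^3$ values, and each variable read is determined by the values read before it. Hence, given the full record of the first $i-1$ runs, $f_i$ is distributed as $f$ conditioned on its values on a set of at most $R^6$ variables of length less than $b$. By Lemma \ref{lem:few}, $\BE(p^M)\le2^{-MR/100}$. Markov's inequality gives
$$
 \BP\big(p>2^{-R/200}\big)\le2^{-R^4/200}.
$$
A test is specified by $O(R^3)$ symbols from a fixed finite alphabet, so there are $2^{O(R^3)}$ tests of size $R$. The result follows by summing over them.
\end{proof}

\subsection{Tame excursions}

\begin{defn}
An excursion of height $R$ is \emph{tame} if:
\begin{itemize}
\item[(T1)] its type word has length at most $R^2$;
\item[(T2)] it contains at most $7$ excursions of height exactly $R/4$;
\item[(T3)] it contains at most $R/32$ turning excursions with heights in $(R/2,R]$, possibly including itself.
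\end{itemize}
\end{defn}

By Lemma \ref{lem:local}, tameness depends only on $f$ and on the program of the excursion, and not on the trajectory in which it occurs. For a nonempty word $u$ over $V$, let $A(u,R)$ be the event that $\Omega_R$ holds and some program with type word $u$ is a tame excursion of height $R$. To decide this one follows trajectories only while their height is at most $R$, so $A(u,R)\in\cF_R$.

\begin{prop}\label{prop:tame}
If $N\le R^2$, then $\BP(A(u,R)\mid\cF_{R/2})\le2^{-R/250}$ for every $u$.
\end{prop}

\begin{proof}
We may assume that $u$ is reduced and $|u|\le R^2$. Let $\mu$ be a tame excursion of height $R$ with type word $u$, and take a chain as in \eqref{eq:spine}. The number of excursions of height $R/4$ inside $\mu_n$ is nondecreasing in $n$, and by (T2) it lies between $1$ and $7$ for $n\ge R/2$. So for some $b\in\{R/2,R/2+r,\ldots,R-r\}$ it is the same for $\mu_b$ and $\mu_{b+r}$. Write $\mu_{b+r}$ as a concatenation $\alpha,\nu,\beta$ with $\nu=\mu_b$.

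Consider the trajectory of the program $\mu_{b+r}$. The part $\alpha$ takes $e$ to an edge $+\zeta$, the part $\nu$ takes $+\zeta$ to an edge $-\zeta'$, and $\beta$ takes $-\zeta'$ back to $e$. Here $|\zeta|=|\zeta'|=r$. During $\alpha$ and $\beta$ the height stays below $r+R/4$, since otherwise there would be an excursion of height $R/4$ outside $\nu$.

The digits of $\zeta$ were introduced by the initial pushes of $\mu_{b+1},\ldots,\mu_{b+r}$. Such a digit can be frozen only if the corresponding excursion turns. By (T3), at most $R/32=r/2$ digits of $\zeta$ are frozen. Thus the following hold:
\begin{enumerate}
\item Applying $\alpha$ to $e$, and applying $\beta$ backwards to $e$, one stays at heights at most $R/2$ and arrives at edges $+\zeta$ and $-\zeta'$ of height $r$. At most $r/2$ digits of $\zeta$ are frozen. The program $\nu$ is an excursion of height $b$.
\item The program $\nu$ takes $+\zeta$ to $-\zeta'$.
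\end{enumerate}

Now regard $(\alpha,\nu,\beta,b)$ as fixed. Condition (1) defines an event in $\cF_b$. On this event, $\cF_b$ determines $\zeta$, $\zeta'$ and the edges $\pm\pi_1,\ldots,\pm\pi_k$ of the trajectory of $\nu$ to which its moves $F_{v_1},\ldots,F_{v_k}$ are applied. By Lemma \ref{lem:local}(2) these data form a test of size $R$ and depth $b$, and by the description in Lemma \ref{lem:local}(1), condition (2) says that the test succeeds. Since $\Omega_R\subset\Omega_{R,b}\in\cF_b$, the probability that $\Omega_R$, (1) and (2) all hold is at most $2^{-R/200}$ given $\cF_b$, and hence also given $\cF_{R/2}$.

There are $O(R^4)$ programs with type word $u$, each with $O(R^4)$ moves. Choosing one of them, four cutting points and $b$, we find $O(R^{20})$ possibilities for $(\alpha,\nu,\beta,b)$. The proposition follows for large $R$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

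\section{The proof of Theorem \ref{thm:one}}

Let $R_0$ be a power of $2$, sufficiently large in terms of $|V|$ and $\epsilon$. Set
$$
 N=R_0^2,\qquad R_j=2^jR_0,\qquad\cG_j=\cF_{R_j},\qquad\delta_j=2^{-R_j/500},\qquad A_j(u)=A(u,R_j).
$$
By Proposition \ref{prop:tame}, these data satisfy \eqref{eq:A}. For large $R_0$ we have
$$
 \sum_{j\ge0}\big(2^{-R_j}+8\delta_j\big)<1 .
$$
By Proposition \ref{prop:all} and Lemma \ref{lem:nest} we can therefore fix $f$ so that all the events $\Omega_{R_j}$, $j\ge 0$, hold, together with the conclusion of Lemma \ref{lem:nest}. Let $\rho$ be the resulting homomorphism of Lemma \ref{lem:rep}. The rest of the argument is deterministic.

Let $\gamma\in W\setminus\{1\}$, and put $g=|\gamma|$ and $g_0=|\gamma|_{S_0}$. Write $\gamma=s_g\cdots s_1$ and consider the trajectory of the expansion of $s_1\cdots s_g$. It ends at $\rho(\gamma)e$. The move $\theta$ is applied $Ng_0$ times, there are at most $g$ turns, and the type word $u$ has length at most $3g$. We claim that
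\begin{equation}\label{eq:pops}
 \text{the number of pops is at most }6R_0\,g .
\end{equation}

Let $n_h$ be the number of excursions of height $h$, so that the number of pops is $\sum_hn_h$. The sequence $n_h$ is nonincreasing by \eqref{eq:spine}, and $n_h\le3g$ by Lemma \ref{lem:local}(2). Hence
\begin{equation}\label{eq:sum}
 \sum_hn_h\le3R_0\,g+\Sigma,\qquad\text{where}\quad\Sigma=\sum_{j\ge0}R_j\,n_{R_j}<\infty .
\end{equation}

\noindent\textbf{The tame excursions.} Let $t_j$ be the number of tame excursions of height $R_j$. Each of them occupies a nonempty interval $I$ of $u$, and $A_j(u_I)$ holds by Lemma \ref{lem:local}. The pairs $(I,j)$ obtained in this way, for $j\ge0$, form a nest. Taking logarithms in Lemma \ref{lem:nest}, we get
$$
 \sum_{j\ge0}R_jt_j\le500\big(1+3g\log_2(4|V|)\big)\le Cg,
$$
where $C$ depends only on $|V|$.

\medskip

\noindent\textbf{The other excursions.} Let $\tau_j$ be the number of turning excursions with heights in $(R_j/2,R_j]$. A turn occurs at relative height $1$ in at most one excursion, so $\sum_j\tau_j\le g$.

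The excursions of height $R_j$ are pairwise disjoint. So at most $3g/R_j^2$ of them violate (T1), at most $n_{R_{j-2}}/8$ violate (T2), and at most $32\tau_j/R_j$ violate (T3). Thus
$$
 R_j\,n_{R_j}\le R_jt_j+\frac{3g}{R_j}+\frac12R_{j-2}\,n_{R_{j-2}}+32\tau_j .
$$
Sum over $j\ge0$. Since $R_{-2}n_{R_{-2}}+R_{-1}n_{R_{-1}}\le\frac94R_0\,g$, we obtain
$$
 \Sigma\le(C+33)g+\tfrac12\big(\Sigma+\tfrac94R_0\,g\big).
$$
So $\Sigma\le3R_0\,g$ when $R_0$ is large. Together with \eqref{eq:sum}, this proves \eqref{eq:pops}.

\medskip

The height $h$ of $\rho(\gamma)e$ equals $Ng_0$, minus the number of turns, minus twice the number of pops. Only turns create frozen digits, so the number $h'$ of unfrozen digits of $\rho(\gamma)e$ is at least $h-g$. Consequently
$$
 Ng_0-14R_0\,g\le h'\le h\le Ng_0 .
$$
Pass to the action on $T$ given by Lemma \ref{lem:trivalent}, and put $\kappa=2|V|N=4|S|R_0^2$. Then
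$$
 \kappa\Big(|\gamma|_{S_0}-\frac{14}{R_0}|\gamma|\Big)\le d(o,\gamma o)\le\kappa|\gamma|_{S_0}.
$$
Taking $R_0\ge14/\epsilon$ completes the proof of Theorem \ref{thm:one}.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
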